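# Counterexamples to the Thomas–Yau conjectures and to the existence of geodesics of positive Lagrangians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many distinct closed embedded special Lagrangians that are Hamiltonian isotopic to one another through positive Lagrangians. They exist in flat tori of every complex dimension $n\ge3$, and in a compact Ricci-flat threefold with holonomy $SU(3)$. This disproves the uniqueness assertion of Thomas's conjecture. It also shows that Solomon's space of positive Lagrangians, although non-positively curved, can contain points joined by no geodesic, even approximately. We then construct embedded Lagrangians of arbitrarily small phase variation that satisfy both hypotheses of the Thomas–Yau flow conjecture but are Hamiltonian isotopic to no special Lagrangian.

## 1. Introduction

A *Calabi–Yau manifold* is a compact Kähler manifold $(X,\omega)$ with a holomorphic volume form $\Omega$ such that $\Omega|_L=e^{i\theta}\,\mathrm{vol}$ on every oriented Lagrangian $L$. In particular the metric is Ricci-flat. Lagrangians are closed, oriented and embedded unless stated otherwise. We call $L$ *positive* (or almost calibrated) if $|\theta|<\pi/2$, and *special* if $\theta=0$. Put $Z(L)=\int_L\Omega$ and $\phi(L)=\arg Z(L)$.

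### The conjectures and what was known

Thomas [Th, Conjecture 5.2] conjectured that a Hamiltonian isotopy class of graded Lagrangians contains a special Lagrangian if and only if it is stable, and that this representative is unique. The class is unstable if it contains a graded connected sum $L_1\#L_2$ with $\phi(L_1)\ge\phi(L_2)$.

Thomas and Yau [TY, Conjecture 7.3] conjectured that mean curvature flow from $L$ converges to a special Lagrangian in its Hamiltonian class, provided one of the following holds for all graded connected sums $L_1\#L_2$ in that class:
$$[\phi(L_1),\phi(L_2)]\not\subset(\inf\nolimits_L\theta,\ \sup\nolimits_L\theta),\qquad\text{or}\qquad \mathrm{Vol}(L)\le|Z(L_1)|+|Z(L_2)|.\tag{1}$$
Here $Z(L_i)\ne0$, so that the phases are defined.

Uniqueness is a theorem when Floer cohomology is unobstructed [TY, Theorem 4.3]; see [IJO, Im, Li2] for extensions. Lotay and Oliveira [LO] proved circle-invariant versions of the conjectures in dimension two. Neves [Ne] constructed finite-time singularities of the flow, but his initial data are not almost calibrated. Joyce [J3, §1] wrote that he knew no almost calibrated counterexample to the precise conjectures, although he expected some to exist. I know of none found since.

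Solomon [S1, S2] proposed an approach that needs no Floer theory. An exact isotopy class $\mathcal O$ of positive Lagrangians carries the metric $(h,k)=\int hk\,\mathrm{Re}\,\Omega$, which has non-positive curvature. Special Lagrangians are the critical points of a geodesically convex functional. The program of [S2] is to construct geodesics, or approximations to them, and to deduce uniqueness of special Lagrangians in $\mathcal O$ and criteria for their existence.

Geodesics have been constructed in a weak sense for graphs [RS], under $O(n)$ symmetry [SY1], and by perturbation [SY2]. Solomon and Yavetz [SYa] recently proved that the distance is non-degenerate on uniformly positive Lagrangians, under a rationality hypothesis.

### Results

Let $\zeta=e^{2\pi i/3}$ and $E=\mathbb C/\mathbb Z[\zeta]$. Give $E^n$ the standard forms $\omega_0=\sum dx_j\wedge dy_j$ and $\Omega_0=dz_1\wedge\dots\wedge dz_n$. Let $Y$ be the crepant resolution of $E^3/\langle\zeta\rangle$. It is a simply connected projective threefold with trivial canonical bundle [Be], so its Ricci-flat Kähler metrics have holonomy $SU(3)$.

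Write $L\sim_\varepsilon L'$ if a Hamiltonian isotopy carries $L$ to $L'$ through Lagrangians with $|\theta|<\varepsilon$.

**Theorem A (non-uniqueness).** *Let $0<\varepsilon\le\pi/2$. Let $X$ be $E^n$ with $n\ge3$, or $Y$ with a suitable Ricci-flat metric. There are a smooth family $(L_s)_{|s|<\rho}$ of pairwise distinct connected special Lagrangians in $X$ and a dense subgroup $G\subset\mathbb R$ such that*
$$L_s\sim_\varepsilon L_{s'}\quad\text{whenever } s-s'\in G.$$
*In particular, a single class $\mathcal O$ contains infinitely many special Lagrangians.*

**Corollary B (no geodesics).** *Fix two distinct special Lagrangians in such a class $\mathcal O$. There is $c>0$ such that every smooth path $(\Lambda_t)_{0\le t\le1}$ in $\mathcal O$ joining them, with velocity $h_t$, satisfies*
$$\int_0^1\!\!\int_{\Lambda_t}\frac{Dh}{dt}\,\mathrm{Im}\,\Omega\ dt\le-c,$$
*where $D$ is the Levi-Civita connection. Hence they are not joined by a geodesic, by a solution of the regularized equation $Dh/dt=\kappa\tan\theta$ with $\kappa>0$, or by a sequence of paths whose accelerations tend to zero in $L^1(\mathrm{vol}\,dt)$.*

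**Theorem C (non-existence).** *There is a flat Calabi–Yau torus $X$ of complex dimension three that contains, for every $\varepsilon>0$, a connected Lagrangian $\Lambda$ with $|\theta|<\varepsilon$, $Z(\Lambda)>0$, and the following properties.*

*(a) If $[\Lambda]=\beta_1+\beta_2$ in $H_3(X;\mathbb Z)$ and both $Z(\beta_i)$ are non-zero, then $\mathrm{Vol}(\Lambda)<|Z(\beta_1)|+|Z(\beta_2)|$, and the two numbers $\arg Z(\beta_i)$ do not both lie in $[\inf\theta,\sup\theta]$. Thus $\Lambda$ satisfies both conditions in (1).*

*(b) If $\Lambda$ is Hamiltonian isotopic to a graded connected sum $L_1\#L_2$ of transverse positive Lagrangians, then $\phi(L_1)<\phi(L_2)$.*

*(c) No special Lagrangian is Hamiltonian isotopic to $\Lambda$.*

Parts (a) and (c) disprove [TY, Conjecture 7.3], whatever notion of convergence is used. Part (b) is Thomas's stability condition for positive summands meeting transversally. Thomas also allows sums along clean intersections of positive dimension. These are covered by (a), but we do not treat them in (b).

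The later conjectures of Joyce [J3] and Li [Li1] concern unobstructed objects of the Fukaya category and allow immersed or singular representatives. Our results do not contradict them. They show that the original formulation cannot be kept. In particular, the unobstructedness hypothesis in the Thomas–Yau uniqueness theorem cannot be removed, and cannot be replaced by positivity of the isotopy.

### Method

For Theorem A we build a special Lagrangian in which two sheets are joined by necks arranged along a circle. Rotating the necks once around the circle is a Hamiltonian loop of small phase whose monodromy has infinite order. Two such loops act on McLean's moduli space with non-discrete orbits. The passage from monodromy to accumulating Hamiltonian orbits is familiar for Chekanov's product tori, which have non-zero Maslov class [Ch]; see also [BCL].

For Theorem C, a calibration argument confines all special Lagrangians in a certain homology class to a neighbourhood of two linear tori, up to translation. This bounds a Hamiltonian invariant on them. A small Lagrangian perturbation then exceeds the bound.

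## 2. Tools

**Nearby Lagrangians.** Suppose $L'$ is $C^1$-close to $L$. Define $[L':L]\in H^1(L;\mathbb R)$ by assigning to a loop in $L$ the $\omega$-area of a thin cylinder joining it to a nearby loop in $L'$. In a Weinstein neighbourhood, $L'$ is the graph of a closed form representing this class up to a fixed sign. The class is additive and natural under symplectomorphisms. If it vanishes we call $L'$ an *exact graph* over $L$. We use the same terms for domains in Lagrangians. Recall that an exact isotopy of closed embedded Lagrangians extends to an ambient Hamiltonian isotopy.

**Indices.** Let $\Pi,\Pi'$ be transverse positive Lagrangian 3-planes with phases $\theta,\theta'$. There is an oriented orthonormal basis $e_j$ of $\Pi$ such that the vectors $e^{i\alpha_j}e_j$ span $\Pi'$, with $0<\alpha_j<\pi$. The number
$$\mathrm{ind}(\Pi,\Pi')=(\alpha_1+\alpha_2+\alpha_3+\theta-\theta')/\pi$$
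is an integer, and $\mathrm{ind}(\Pi,\Pi')+\mathrm{ind}(\Pi',\Pi)=3$. The basis $e^{i\alpha_j}e_j$ has orientation $(-1)^{\mathrm{ind}}$ in $\Pi'$. So the intersection sign is $(-1)^{\mathrm{ind}}$, up to a universal sign.

We write $\Pi\to\Pi'$ if the index is 1. For special planes the index is 1 or 2, so there is an arrow in exactly one direction, determined by the intersection sign. For example,
$$\zeta\mathbb R^3\to\mathbb R^3\to\zeta^2\mathbb R^3\to\zeta\mathbb R^3,\tag{2}$$
all the angles being $\pi/3$. In the convention of Thomas and Yau, the graded sum $L_1\#L_2$ of transverse Lagrangians is defined when $TL_2\to TL_1$ at every intersection point. It is obtained by inserting a neck $S^2\times[0,1]$ at each of these points.

We use four known results.

**(M) Deformations** [Mc; J2, §2]. Let $L$ be connected and special. For small $a\in H^1(L;\mathbb R)$ there is a special Lagrangian $L(a)$, depending smoothly on $a$, with $L(0)=L$ and $[L(a):L]=a$.

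Suppose instead that the Calabi–Yau structure near $L$ is slightly perturbed, keeping $\omega$ fixed and $\int_L\mathrm{Im}\,\Omega=0$. Then a small exact graph over $L$ is special for the new structure. This also holds for immersed $L$.

**(A) Compactness and regularity** [HL, Al, Si]. Consider a sequence of special Lagrangians in a fixed homology class, for smoothly converging Calabi–Yau structures. A subsequence converges as currents to a special Lagrangian integral cycle. The volume measures converge, and the supports converge in Hausdorff distance. Where the limit is smooth of multiplicity one, the members of the subsequence are eventually single graphs converging in $C^\infty$.

**(G1) Gluing** (Joyce [J2, Theorem 9.7]; the construction is in [J1, Theorem 5.3 and §6]). Let $N$ be an immersed special Lagrangian in a Calabi–Yau threefold whose only self-intersections are transverse double points. Form the directed graph with a vertex for each component of the domain of $N$ and an arrow for each double point. Suppose that this graph is connected and every arrow lies on a directed cycle.

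Then for small $t>0$ there are connected embedded special Lagrangians $\widetilde N_t$, obtained by inserting a neck at each double point, which converge to $N$ as currents as $t\to0$. Each is a Hamiltonian deformation, of $C^0$ size $o(1)$, of a Lagrangian that equals $N$ outside balls of radius $o(1)$ about the double points.

Joyce's hypothesis is that the arrows have positive weights balanced at every vertex. Such weights are obtained by adding directed cycles. The last sentence of (G1), together with (A), gives:

> $(*)$ Over any compact domain in $N$ that avoids the double points, $\widetilde N_t$ is an *exact* graph tending to zero in $C^\infty$.

Indeed, the Hamiltonian deformation carries a loop in this domain to a nearby loop in $\widetilde N_t$ along a thin cylinder of zero area.

**(G2) Gluing in families** (Joyce [J2, Theorem 9.10]). Let $N_1,N_2$ be connected special Lagrangians in a Calabi–Yau threefold that meet transversally in a single point, with $N_1\to N_2$. Vary the Calabi–Yau structure in a smooth family with $\omega$ fixed. For all sufficiently small parameters at which $\phi(N_1)>\phi(N_2)$, there is an embedded Lagrangian of constant phase that is a connected sum of small deformations of $N_1$ and $N_2$.

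## 3. Rotating necks around a circle

In $(\mathbb C/\mathbb Z)\times\mathbb C^2$, let $d=(y_1^2+|z_2|^2+|z_3|^2)^{1/2}$ be the distance to the circle $(\mathbb R/\mathbb Z)\times\{0\}$. The *model tube* is $U=\{d<6r\}$, with the forms $\omega_0,\Omega_0$. The two special Lagrangian sheets
$$S^+=(\mathbb R/\mathbb Z)\times\mathbb R\times\mathbb R,\qquad S^-=(\mathbb R/\mathbb Z)\times\zeta\mathbb R\times\zeta^2\mathbb R$$
meet along this circle.

For $S^+$ use the coordinates $q+ip=(z_1,z_2,z_3)$. For $S^-$ use $q+ip=(z_1,\zeta^{-1}z_2,\zeta^{-2}z_3)$. In both cases $\omega_0$ and $\Omega_0$ have their standard form and the sheet is $\{p=0\}$. The graph of $du$ means $\{p=\nabla u(q)\}$.

**Lemma 1.** *Given $r,\varepsilon>0$, there is $\eta>0$ with the following property. Let $U$ be symplectically embedded in a Calabi–Yau threefold $X$, with $|\Omega-\Omega_0|<\eta$ on $U$. Let $L\subset X$ be special. Suppose that in the shell $\{r\le d\le5r\}$ it coincides with the union of the graphs of $du^+$ and $du^-$, where $u^\pm$ are functions on $S^\pm\cap\{r/2<d<6r\}$ with $\|u^\pm\|_{C^2}<\eta$.*

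*Then there is an exact loop of Lagrangians with $|\theta|<\varepsilon$, based at $L$, whose monodromy on $H_1(L)$ is*
$$c\longmapsto c+(c\cdot T^+)(\gamma^+-\gamma^-).\tag{3}$$
*Here $T^\pm\subset L$ is the torus over $S^\pm\cap\{d=3r\}$, co-oriented inwards, and $\gamma^\pm\subset T^\pm$ is a circle in the $x_1$ direction.*

Nothing is assumed about the shape of $L$ in $\{d<r\}$.

*Proof.* Let $R_s$ be translation by $s$ in $x_1$, so that $R_1$ is the identity. On each sheet choose a function $\chi$ of $d$ that equals 1 for $d\le2r$ and 0 for $d\ge4r$. Put
$$u_s^\pm=\chi\,(u^\pm\circ R_{-s})+(1-\chi)\,u^\pm,\qquad 0\le s\le1.$$
Define $\Lambda_s$ to be $R_s(L)$ in $\{d\le r\}$, the union of the graphs of $du_s^\pm$ in the shell, and $L$ elsewhere. For small $\eta$ these pieces fit together smoothly, and the two graphs are disjoint in the shell. So $\Lambda_s$ is an embedded Lagrangian. Because $u^\pm$ are single-valued, $\Lambda_1=\Lambda_0=L$.

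The velocity one-form of this isotopy is $dh_s$, where $h_s=y_1$ on the inner part, $h_s=-\partial_su_s^\pm$ on the graphs, and $h_s=0$ outside. These definitions agree, since where $\chi=1$ we have
$$-\partial_su_s^\pm=\partial u_s^\pm/\partial q_1=p_1=y_1.$$
Thus the loop is exact.

The functions $u_s^\pm$ have $C^2$ norm $O(\eta)$, so their graphs have phase $O(\eta)$. The inner part also has phase $O(\eta)$, because $L$ is special, $R_s$ preserves $\Omega_0$, and $|\Omega-\Omega_0|<\eta$. The constants depend only on $r$. Hence $|\theta|<\varepsilon$ for small $\eta$.

Parametrize the isotopy by $R_s$ on the inner part, by $q\mapsto R_{s\chi(q)}q$ on the graphs, and by the identity outside. At $s=1$ this is the identity except on collars of $T^\pm$. A path crossing the collar of $T^\pm$ inwards acquires one copy of $\gamma^\pm$. The monodromy is therefore
$$c\mapsto c+(c\cdot T^+)\gamma^++(c\cdot T^-)\gamma^-.$$
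Since $T^+\cup T^-$ bounds the inner part of $L$, we have $c\cdot T^-=-c\cdot T^+$. This gives (3). ∎

**Lemma 2.** *Let $L$ be connected and special. Let $0\ne\sigma\in H^1(L;\mathbb R)$, and let $\delta_1,\delta_2\in H_1(L;\mathbb R)$ be linearly independent with $\sigma(\delta_i)=0$. Suppose that two exact loops based at $L$, with $|\theta|<\varepsilon$, have monodromies*
$$c\mapsto c+\sigma(c)\delta_1\qquad\text{and}\qquad c\mapsto c-\sigma(c)\delta_2.$$
*Then the conclusion of Theorem A holds for a family of deformations of $L$.*

*Proof.* Extend one of the loops to a Hamiltonian isotopy $\Phi_s$, and put $\varphi=\Phi_1|_L$. For small $a$, all the Lagrangians $\Phi_s(L(a))$ have $|\theta|<\varepsilon$. The last of them is close to $L$, and
$$[\Phi_1(L(a)):L]=(\varphi^{-1})^*a.$$
So $\Phi_1(L(a))$ and $L((\varphi^{-1})^*a)$ are graphs of small cohomologous closed forms on $L$. Linear interpolation between these forms is an exact isotopy with $|\theta|<\varepsilon$. Applying this to both loops and their inverses gives
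$$L(a)\sim_\varepsilon L\big(a\pm a(\delta_i)\sigma\big),\qquad i=1,2,\tag{4}$$
for all $a$ in some ball $|a|<3\rho$. We choose the norm so that $|\sigma|=1$.

Since the $\delta_i$ are independent, we can fix $a$ with $|a|<\rho$ such that the numbers $m_i=a(\delta_i)$ satisfy $0<|m_i|<\rho$ and $m_1/m_2\notin\mathbb Q$. Put
$$L_s=L(a+s\sigma),\qquad G=\mathbb Zm_1+\mathbb Zm_2.$$
The $L_s$ are pairwise distinct, and $G$ is dense. Since $\sigma(\delta_i)=0$, (4) gives $L_s\sim_\varepsilon L_{s\pm m_i}$ whenever $|s|<2\rho$.

Now let $|s|,|s'|<\rho$ with $s'-s\in G$. Write $s'-s$ as a finite sum of steps $\pm m_i$. Starting from $s$, always take an unused step that points towards $s'$, and stop on reaching $s'$. Such a step exists because the unused steps sum to the remaining displacement. No step overshoots $s'$ by as much as $\rho$, so we stay in $(-2\rho,2\rho)$. Hence $L_s\sim_\varepsilon L_{s'}$. ∎

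## 4. Proof of Theorem A for tori

Let $\ell_j\subset E$ be the image of the oriented line $\zeta^j\mathbb R$, for $j=0,1,2$. Translates of two different $\ell_j$ meet in exactly one point. It suffices to treat $E^3$, since we can then multiply by $\ell_0^{\,n-3}\subset E^{n-3}$.

**Step 1: five linear tori.** Choose $e\in E\setminus\ell_0$ and put
$$A_1=\ell_0^3,\qquad A_2=\ell_0\times(\ell_0+e)\times\ell_0,\qquad B=\ell_0\times\ell_1\times\ell_2.$$
Let $P$ and $Q$ be generic translates of $\ell_1^3$ and $\ell_2^3$. All five tori are special, and $A_1\cap A_2=\emptyset$.

The torus $B$ is disjoint from $P$, because their second factors are distinct parallel circles. Likewise it is disjoint from $Q$, by the third factors. It meets each $A_i$ in one circle $C_i=\ell_0\times\{\text{point}\}$.

Choose $r$ so small that the $6r$-neighbourhoods $U_i$ of $C_i$ are model tubes with disjoint closures. We also require that $\overline U_i$ meets the five tori only in the sheets $S^+\subset A_i$ and $S^-\subset B$. Let $\eta$ be given by Lemma 1. Each perturbation below is taken small compared with $\eta$ and with all previous choices.

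**Step 2: the first gluing.** The union $A_1\cup A_2\cup P\cup Q$ has only transverse double points. By (2) its arrows are $P\to A_i\to Q\to P$, for $i=1,2$. So (G1) gives a connected embedded special Lagrangian $K$ close to this union. By $(*)$, $K$ is a small exact graph over $S^+$ in each $U_i$.

**Step 3: making $B$ transverse to $K$.** Consider the projections
$$y:E^3\to E/\ell_0,\qquad \mathrm{pr}:E^3\to E/\ell_1\times E/\ell_2$$
from the first factor and from the last two factors. The tori $B_v=\{y=0,\ \mathrm{pr}=v\}$ are translates of $B=B_0$. For small $v$, $B_v$ is a small exact graph over $S^-$ in each tube, with potential linear in $q_2,q_3$.

We claim that $B_v$ is transverse to $K$ for almost every $v$. Locally $y$ is the linear function $y_1$. It is therefore harmonic on the connected, real-analytic, minimal submanifold $K$. It is not constant, because part of $K$ is close to $P$.

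The critical set of $y|_K$ is real analytic of dimension at most one. Otherwise it would contain a piece of analytic surface, and uniqueness in the Cauchy–Kovalevskaya theorem would force $y|_K$ to be constant. So almost every $v$ lies outside the image of this set under $\mathrm{pr}$. By Sard's theorem, almost every $v$ is also a regular value of $\mathrm{pr}$ on the surface $\{y=0,\ dy\ne0\}\subset K$. For such $v$, the point $(0,v)$ is a regular value of $(y,\mathrm{pr})|_K$. This proves the claim.

Fix a small such $v$. Then $K\cap B_v$ is finite and lies in the regions $\{d<r/4\}$ of the two tubes.

**Step 4: each tube contains arrows in both directions.** In $U_i$, the set $K\cap\{\mathrm{pr}=v\}$ is a circle $C'$ that is $C^1$-close to $C_i$. Since $K$ is an exact graph over $S^+$,
$$\oint_{C'}(y_1\,dx_1+y_2\,dx_2+y_3\,dx_3)=0.$$
The projection of $C'$ to the coordinates $(z_2,z_3)$ is a loop in a translate of the Lagrangian plane $\zeta\mathbb R\times\zeta^2\mathbb R$. So $y_2\,dx_2+y_3\,dx_3$ integrates to zero, and
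$$\oint_{C'}y_1\,dx_1=0.$$
As $dx_1$ is nowhere zero on $C'$, the function $y_1|_{C'}$ has a zero. Its zeros are the points of $K\cap B_v$ in $U_i$, and they are simple by transversality. Thus $y_1$ crosses zero both upwards and downwards. These crossings have opposite intersection signs, so they give arrows $K\to B_v$ and $B_v\to K$.

**Step 5: the second gluing.** By Step 4, (G1) applies to $N=K\cup B_v$. Let $L$ be a resulting connected embedded special Lagrangian, close to $N$. By $(*)$ and additivity, $L$ consists of two small exact graphs over $S^\pm$ in the shell of each tube. Lemma 1 therefore gives an exact loop for each tube. Denote the corresponding tori and circles by $T_i^+$ and $\gamma_i^\pm$, and put
$$\delta_i=\gamma_i^+-\gamma_i^-,\qquad \sigma(c)=c\cdot T_1^+.$$

We check the hypotheses of Lemma 2.

- The manifold $L$ is obtained from the disjoint union of the five tori by removing balls and attaching copies of $S^2\times[0,1]$. Hence $H_1(A_1)\oplus H_1(A_2)\oplus H_1(B)$ injects into $H_1(L)$. The class $\gamma_i^+$ is non-zero in $H_1(A_i)$, and $\gamma_i^-$ lies in $H_1(B)$. So $\delta_1,\delta_2$ are independent.
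- The circles $\gamma_i^\pm$ can be moved off $T_1^+$, so $\sigma(\delta_i)=0$.
- Take a loop that passes from $K$ to $B_v$ through a neck in $U_1$ and returns through a neck in $U_2$. It has intersection number one with $T_1^+$. So $\sigma\ne0$.
- Every neck between $K$ and $B_v$ lies in the inner part of a tube. Hence $T_1^+\cup T_2^+$ bounds the part of $L$ that comes from $K$ outside the two solid tori. So $c\cdot T_2^+=-\sigma(c)$.

By (3), the two loops have the monodromies required in Lemma 2. ∎

## 5. Proof of Theorem A for $Y$

For $b\in E^3$ put $g(z)=\zeta z+b$. This automorphism has order three, preserves $\omega_0$ and $\Omega_0$, and is conjugate by a translation to multiplication by $\zeta$. So
$$Y^\circ=(E^3\setminus\mathrm{Fix}\,g)/\langle g\rangle$$
is the complement in $Y$ of the 27 exceptional divisors $D_j$.

For small $\lambda>0$, let $\omega_\lambda$ be the Ricci-flat Kähler form in the class $[\omega_0]-\lambda\sum[D_j]$. It is known that $\omega_\lambda\to\omega_0$ in $C^\infty$ on compact subsets of $Y^\circ$ as $\lambda\to0$ [Lu, To]. We project the construction of Section 4 to $Y^\circ$, and carry out the second gluing in $Y$.

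**Choice of $b$.** The tori $g(B)$ and $g^{-1}(B)$ are translates of $\ell_1\times\ell_2\times\ell_0$ and $\ell_2\times\ell_0\times\ell_1$. Each is parallel to $A_i$ in one factor, to $P$ in another, and to $Q$ in the third. For generic $b$ they are therefore disjoint from $A_1\cup A_2\cup P\cup Q$. For dimension reasons, the circles $g^{\pm1}(C_i)$ are generically disjoint from all five tori.

Fix such a $b$. Carry out Steps 1–4 with $r$ and the perturbations small enough. Then, with $N=K\cup B_v$ and $V=\overline U_1\cup\overline U_2$,
$$g^{\pm1}(B_v)\cap K=\emptyset,\qquad g^{\pm1}(V)\cap(N\cup V)=\emptyset.\tag{5}$$
These conditions are open in $b$. Keeping $N$ fixed, we perturb $b$ so that in addition:

1. $g(N)$ is transverse to $N$;
2. $g^{\pm1}(N)$ avoids the double points of $N$;
3. there is no $z$ with $z,gz,g^2z\in N$.

The first two conditions hold for almost every $b$, by Sard's theorem.

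For the third, let $\widehat N=K\sqcup B_v$. If $z'=gz$, then $b=z'-\zeta z$ and $g^2z=F(z,z')$, where $F(z,z')=-\zeta z-\zeta^2z'$. The differential of $F:\widehat N\times\widehat N\to E^3$ has rank greater than three unless $T_z\widehat N=\zeta\,T_{z'}\widehat N$. This equality does not hold identically on any component, because the tangent plane of $K$ is not constant and $TB\ne\zeta\,TB$. By analyticity the rank exceeds three almost everywhere. So $F^{-1}(N)$ has measure zero in the six-manifold $\widehat N\times\widehat N$. Its image under $(z,z')\mapsto z'-\zeta z$ has measure zero in $E^3$, and it contains every $b$ that violates condition 3.

Condition 3 also excludes fixed points of $g$ on $N$. So $N$ projects to an immersed special Lagrangian $\overline N\subset Y^\circ$ with only transverse double points. By (5) the two tubes embed disjointly in $Y^\circ$, and $\overline N$ agrees with $N$ in them. Every new double point lies outside the tubes and joins $K$ to itself or $B_v$ to itself.

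**Passing to the Ricci-flat metric.** Take a compact smooth domain $W\subset Y^\circ$ containing $\overline N$ and the closed tubes in its interior. On $W$ the form $\omega_\lambda-\omega_0$ is exact and tends to zero, so it has primitives tending to zero. After shrinking $W$ slightly, Moser's argument gives embeddings $\psi_\lambda:W\to Y$ that converge to the inclusion and satisfy $\psi_\lambda^*\omega_\lambda=\omega_0$.

The normalized holomorphic volume form of $(Y,\omega_\lambda)$ is a positive multiple of the extension of $\Omega_0$. Its pullback $\Omega_\lambda$ under $\psi_\lambda$ tends to $\Omega_0$, and $\mathrm{Im}\,\Omega_\lambda$ integrates to zero on both components of $\overline N$. By (M), for small $\lambda$ each component deforms to a small exact graph that is special for $\Omega_\lambda$. The double points and their arrows persist.

Now apply (G1) in $(Y,\omega_\lambda)$. Its hypothesis holds because each new arrow goes from a vertex to itself. The resulting special Lagrangian satisfies the hypotheses of Lemma 1 in both tubes. The four checks in Step 5 are unchanged, since the new necks lie outside the tubes and none of them joins $K$ to $B_v$. Lemma 2 completes the proof. ∎

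## 6. Proof of Corollary B

The computation is the one behind the convexity theorem of [S1]. Parametrize the path so that its velocity is
$$\xi=-J\nabla h-\tan\theta\,\nabla h.$$
Then on $\Lambda_t$ we have $i_\xi\omega=dh$ and
$$i_\xi\Omega=(-i-\tan\theta)\,e^{i\theta}*dh=-i\sec\theta\,*dh.$$
In particular $i_\xi\mathrm{Re}\,\Omega=0$. So in this parametrization $D/dt$ is the ordinary time derivative [S2, §4]. Cartan's formula and Stokes' theorem give
$$\frac d{dt}\int_{\Lambda_t}h\,\mathrm{Im}\,\Omega=\int_{\Lambda_t}\frac{Dh}{dt}\,\mathrm{Im}\,\Omega+\int_{\Lambda_t}\sec\theta\,|dh|^2\,\mathrm{vol}.$$

Both ends of the path are special, so the left side integrates to zero over $[0,1]$. Also $\int_{\Lambda_t}\cos\theta\,\mathrm{vol}=Z(\Lambda_0)$ for all $t$. By the Cauchy–Schwarz inequality,
$$-\int_0^1\!\!\int_{\Lambda_t}\frac{Dh}{dt}\,\mathrm{Im}\,\Omega\,dt\ \ge\ \frac1{Z(\Lambda_0)}\Big(\int_0^1\!\!\int_{\Lambda_t}|dh|\,\mathrm{vol}\,dt\Big)^2.$$
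The integral on the right is the volume swept out by the path. It is at least the flat distance between the distinct currents $\Lambda_0$ and $\Lambda_1$. This distance is positive and independent of the path, which proves the inequality.

The remaining assertions follow because $\mathrm{Im}\,\Omega=\sin\theta\,\mathrm{vol}$ and $\tan\theta\sin\theta\ge0$. ∎

## 7. Proof of Theorem C

### 7.1. The torus

Let $\Gamma=\{m+n\zeta: m,n\in\mathbb Z,\ m+n\text{ even}\}$, the lattice generated by $2$ and $1+\zeta$. Put
$$X=(\mathbb C/\Gamma)\times E\times E,$$
a double cover of $E^3$. The periods of $\omega=\omega_0$ form the group $\varpi\mathbb Z$, where $\varpi=\sqrt3/2$.

Let $A,P\subset X$ be the images of $\mathbb R^3$ and $\zeta\mathbb R^3$. They are connected double covers of $\ell_0^3$ and $\ell_1^3$. They meet at the two points $o=0$ and $o'=(1,0,0)$, with $P\to A$ at both. Put $\beta=[A]+[P]$.

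We keep $\omega$ fixed and deform the complex structure of the first factor. For a large odd integer $k$, put $\tau=\zeta+\zeta^2/k$. Writing $z_1=m+n\zeta$ with $m,n$ real, put $w=m+n\tau$. Let $X_k$ be the flat Calabi–Yau torus with
$$\Omega_k=c_k\,dw\wedge dz_2\wedge dz_3.$$
The constant $c_k\in\mathbb C$ is chosen so that $\Omega_k$ is normalized and $Z(\beta)>0$. Then $\Omega_k\to\Omega_0$ as $k\to\infty$, and
$$Z(A)=2c_k,\qquad Z(P)=2c_k(1+\zeta/k),\qquad\text{so}\quad\phi(A)<\phi(P).\tag{6}$$

The periods of $dw$ are generated by $2$ and $1+\tau=-\zeta^2(k-1)/k$. Since $k$ is odd,
$$Z\big(H_3(X;\mathbb Z)\big)\subset\frac{2c_k}{k}\,\mathbb Z[\zeta],\qquad Z(\beta)=\frac{2c_k}{k}\,(2k+\zeta).\tag{7}$$
Thus all periods lie in a discrete lattice, in which $Z(\beta)$ is a primitive vector.

Let $\mathcal M_k$ be the set of special Lagrangians in $X_k$ of class $\beta$ that are diffeomorphic to
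$$M=T^3\,\#\,T^3\,\#\,(S^1\times S^2).$$
For large $k$ this set is non-empty. Indeed, the structure of $X_k$ descends to $E^3$. There, by (6), (G2) applies to $\ell_1^3\to\ell_0^3$ and gives a special Lagrangian $T^3\#T^3$. The double cover $X\to E^3$ is non-trivial on both summands, so the preimage belongs to $\mathcal M_k$.

### 7.2. Rigidity in the limit

**Lemma 3.** *Every special Lagrangian integral cycle of class $\beta$ in $(X,\omega_0,\Omega_0)$ is a translate of the cycle $A+P$.*

*Proof.* Consider the constant $SO(3)$-invariant forms
$$\Psi=dz_1\wedge d\bar z_2\wedge d\bar z_3+d\bar z_1\wedge dz_2\wedge d\bar z_3+d\bar z_1\wedge d\bar z_2\wedge dz_3,\qquad \psi=3\,\mathrm{Re}\,\Omega_0+2\,\mathrm{Re}(\zeta^2\Psi).$$
After a rotation in $SO(3)$, any special Lagrangian plane has an oriented basis $e^{i\alpha_j}e_j$, where $e_j$ is the standard basis and $\sum\alpha_j\in2\pi\mathbb Z$. Put $u_j=\zeta^2e^{2i\alpha_j}$, so that $u_1u_2u_3=1$. The value of $\psi$ on the plane is
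$$3+2\,\mathrm{Re}(u_1+u_2+u_3)=|1+u_1+u_1u_2|^2\ge0.$$
It vanishes exactly when all $u_j$ equal $\zeta^2$ or all equal $\zeta$. These two cases are the planes $\mathbb R^3$ and $\zeta\mathbb R^3$.

Let $\Sigma$ be a cycle as in the statement. Then $\Sigma(\psi)=\int_\beta\psi=0$, so almost every tangent plane of $\Sigma$ is $\mathbb R^3$ or $\zeta\mathbb R^3$. Write
$$\Sigma=\xi_A\,\mu_A+\xi_P\,\mu_P,$$
where $\xi_A,\xi_P$ are the constant unit 3-vectors of these planes and $\mu_A,\mu_P$ are rectifiable measures of integer multiplicity.

The boundaries of the two terms are distributions with values in $\bigwedge^2\mathbb R^3$ and $\bigwedge^2(\zeta\mathbb R^3)$. These subspaces meet only in zero, so both boundaries vanish. This says that $\mu_A$ is invariant under translation by $A$, and $\mu_P$ under translation by $P$. Being integer rectifiable of finite mass, the two terms are finite sums of translates of $A$ and of $P$ respectively.

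The homology class forces exactly one translate of each. Since $A$ and $P$ are complementary subtori, the two translations can be taken equal. ∎

### 7.3. A Hamiltonian invariant

Let $\Lambda\subset X$ be a Lagrangian for which the kernel of $H_1(\Lambda;\mathbb Z)\to H_1(X;\mathbb Z)$ is infinite cyclic. A generator bounds a 2-chain in $X$, and the $\omega$-area of this chain is well defined modulo $\varpi\mathbb Z$. Let
$$\nu(\Lambda)\in[0,\varpi/2]$$
be the distance from this area to $\varpi\mathbb Z$. It does not depend on the sign of the generator, and it is invariant under Hamiltonian diffeomorphisms.

Fix a small $r>0$ and then $\eta\ll r$. By (A) and Lemma 3, the following holds for all sufficiently large $k$:

> $(**)$ After a translation, every $L\in\mathcal M_k$ is a graph over $A\cup P$ of $C^1$ norm less than $\eta$ outside the balls of radius $r/2$ about $o$ and $o'$. Its volume in the closed balls $D,D'$ of radius $r$ about these points is at most $Cr^3$.

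Otherwise a sequence of counterexamples would have a subsequence converging to a translate of $A+P$, contradicting (A). Here and in the next lemma, $C$ denotes absolute constants.

**Lemma 4.** *If $r,\eta$ are small and $k$ is large, then every $L\in\mathcal M_k$ has $\pi_1(L)=\pi_1(A)*\pi_1(P)*\mathbb Z$, where the first two factors come from the graphs in $(**)$. Moreover $\nu(L)$ is defined, and $\nu(L)\le\varpi/4$.*

*Proof.* Put $W=L\cap D$ and $W'=L\cap D'$. The boundary of $W$ consists of two 2-spheres, close to $A\cap\partial D$ and $P\cap\partial D$. They have linking number $\pm1$ in $\partial D$, so they cannot bound disjoint oriented submanifolds of $D$. Since $L$ is embedded and connected, $W$ is therefore connected. The same holds for $W'$.

Van Kampen's theorem gives
$$\pi_1(L)=\pi_1(A)*\pi_1(P)*\mathbb Z*\pi_1(W)*\pi_1(W').$$
Since $\pi_1(M)$ is generated by seven elements, Grushko's theorem shows that the last two factors are trivial.

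Next we show that the two boundary spheres of $W$ are joined in $W$ by a path of length at most $Cr$. In a minimal 3-fold in Euclidean space, an intrinsic ball of radius $s$ that avoids the boundary has volume $v(s)\ge4\pi s^3/3$. This follows from $3v(s)\le s\,v'(s)$, which is the divergence theorem for the position vector. Take a shortest path in $W$ between the two spheres. Along it choose points spaced $2r$ apart and more than $r$ from the ends. The open intrinsic $r$-balls about these points are disjoint and avoid $\partial W$. The volume bound in $(**)$ bounds their number, which proves the claim. The same argument applies to $W'$.

Now consider three loops in $A\cup P$, all contained in the first factor $\mathbb C/\Gamma$:
$$a=[0,2]\subset A,\qquad p=[0,2\zeta]\subset P,\qquad c=[0,1]\cup[1,1+\zeta].$$
The loop $c$ runs from $o$ to $o'$ in $A$ and returns in $P$. Transfer these loops to $L$, using the graphs outside $D\cup D'$ and paths of length at most $Cr$ in $W$ and $W'$. Then
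$$H_1(L)=H_1(A)\oplus H_1(P)\oplus\mathbb Zc.$$
The sum of the first two summands maps isomorphically onto a subgroup of index two in $H_1(X)$, and the image of $c$ is not in this subgroup. Hence the kernel of $H_1(L)\to H_1(X)$ is infinite cyclic, generated by $2c-a-p$.

The original cycle $2c-a-p$ is null-homologous in $\mathbb C/\Gamma$. It consists of edges of the tiling by parallelograms with sides $1$ and $\zeta$, each of area $\varpi$. So it bounds a chain with area in $\varpi\mathbb Z$. The transferred cycle is $C\eta$-close to it outside $D\cup D'$. Inside these balls it consists of boundedly many arcs of length at most $Cr$. The difference of the two cycles therefore bounds a chain of area at most $C(r^2+\eta)$. So $\nu(L)\le C(r^2+\eta)\le\varpi/4$ for small $r$ and $\eta$. ∎

### 7.4. The counterexample

Fix $r,\eta$ and an odd $k$ for which $\mathcal M_k\ne\emptyset$ and Lemma 4 holds. The torus of Theorem C is $X_k$. Put
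$$\nu_*=\sup_{L\in\mathcal M_k}\nu(L)\le\varpi/4.$$

**Construction and proof of (c).** Let $L\in\mathcal M_k$ be translated as in $(**)$. Over the annulus $\{r<|x|<4r\}\subset A$ centred at $o$, it is a graph $y=\nabla u(x)$. Fix a smooth function $\chi$ equal to 1 for $|x|\le2r$ and to 0 for $|x|\ge3r$. Replace $u$ by $u+s\chi$, and call the resulting Lagrangian $L^s$.

By $(**)$ there are constants $s_0,C_0>0$, *independent of $L\in\mathcal M_k$*, such that for $|s|<s_0$ the Lagrangian $L^s$ is embedded and has $|\theta|\le C_0|s|$. Indeed, the modified part stays a fixed distance from the other sheet, and its tangent planes move by $O(s)$.

The loop $c$ crosses the annulus once, while $a$ and $p$ cross it algebraically zero times. So in passing from $L$ to $L^s$, the area bounded by $2c-a-p$ changes by $2s$, up to a fixed sign.

Given $\varepsilon$, take $0<s<\min(s_0,\ \varepsilon/C_0,\ \varpi/8)$. Choose $L\in\mathcal M_k$ with $\nu(L)>\nu_*-s$. One of the two Lagrangians $\Lambda=L^{\pm s}$ then satisfies
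$$\nu(\Lambda)=\nu(L)+2s>\nu_*.$$
It has $|\theta|<\varepsilon$ and class $\beta$. Any Lagrangian of constant phase that is Hamiltonian isotopic to $\Lambda$ has phase zero, since $Z(\beta)>0$. It would therefore lie in $\mathcal M_k$ and have $\nu>\nu_*$, which is impossible. This proves (c).

**Proof of (a).** Write $Z=Z(\beta)>0$. The function $z\mapsto|z|+|Z-z|-Z$ on $\mathbb C$ is non-negative and proper, and it vanishes only on the segment $[0,Z]$. By (7), the only lattice points on this segment are its endpoints. So there is $\delta>0$, depending only on $k$, such that
$$|Z(\beta_1)|+|Z(\beta_2)|\ge Z+\delta$$
for every decomposition as in (a).

We may decrease $\varepsilon$ before constructing $\Lambda$ so that $\varepsilon<\pi/2$ and $Z/\cos\varepsilon<Z+\delta$. Then
$$\mathrm{Vol}(\Lambda)\le Z/\cos\varepsilon<|Z(\beta_1)|+|Z(\beta_2)|.$$
If both arguments $\arg Z(\beta_i)$ lay in $(-\varepsilon,\varepsilon)$, taking real parts would give $|Z(\beta_1)|+|Z(\beta_2)|\le Z/\cos\varepsilon$, a contradiction.

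**Proof of (b).** Suppose that $\Lambda$ is Hamiltonian isotopic to $L_1\#L_2$. Let $N_1,\dots,N_m$, with $m\ge2$, be the components of $L_1\sqcup L_2$. Then $\pi_1(\Lambda)$ is the free product of the groups $\pi_1(N_j)$ and a free group. By Lemma 4 it is also $\pi_1(A)*\pi_1(P)*\mathbb Z$. Taking group homology gives
$$\mathbb Z[A]\oplus\mathbb Z[P]=H_3(\pi_1\Lambda)=\bigoplus_jH_3(\pi_1N_j),\qquad [A]+[P]=[\Lambda]=\sum_j[N_j].$$

By Kurosh's theorem, each of the subgroups $\pi_1(A),\pi_1(P)\cong\mathbb Z^3$ is conjugate into a single $\pi_1(N_j)$. So each of $[A]$ and $[P]$ lies in a single summand. It follows that each $[N_j]$ is one of $0$, $[A]$, $[P]$ and $[A]+[P]$. Since $X$ is aspherical, the same holds in $H_3(X)$.

A positive Lagrangian is not null-homologous. Hence $m=2$ and $\{[L_1],[L_2]\}=\{[A],[P]\}$.

At every intersection point $TL_2\to TL_1$, and we also have $P\to A$. So the intersection number $L_2\cdot L_1$ has the same sign as $P\cdot A=-A\cdot P\ne0$. This forces $[L_2]=[P]$ and $[L_1]=[A]$. By (6), $\phi(L_1)<\phi(L_2)$. ∎
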